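\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Hypersurfaces with pinched curvature]{Sharp rigidity and topological flexibility for hypersurfaces with pinched $k$-th mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Soap Bubble Theorem, pinching, scalar curvature, immersed hypersurfaces, stability, handlebodies.}
\subjclass{Primary 53C24, 53C42; Secondary 53A10, 57R65}

\begin{document}

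\begin{abstract}
We study closed hypersurfaces of $\RR^{n+1}$ whose $k$-th mean curvature $H_k$ is almost constant, with no bound on the area or on the second fundamental form.

For $k\geq2$ we prove that a closed \emph{immersed} hypersurface with $H_k>0$, contained in a ball of radius $R$, differs from a finite collection of unit spheres by at most $C(n)(1+R)\|H_k-1\|_{L^1}$. The linear rate is optimal, and so is the factor $R$ when $k<n$. For $k=2$ this is a sharp quantitative form of the recent solution of Yau's problem on hypersurfaces of constant scalar curvature.

When the diameter is free, pinching is flexible: for $1\leq k<n$, every domain built from handles of index at most $(n-k)/2+1$ is isotopic to one whose boundary has $H_k$ arbitrarily close to $1$. Hence, for $k\geq n-2$, an isotopy class contains arbitrarily well pinched hypersurfaces if and only if it contains one with $H_k>0$. This settles the topological side of Gromov's question on mean curvature pinching in $\RR^4$.
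\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $H_k$ be the $k$-th mean curvature of a hypersurface of $\RR^{n+1}$, $n\geq2$, normalized to be $1$ on the unit sphere. Thus $H_1$ is the mean curvature and $n(n-1)H_2$ is the scalar curvature. By the theorems of Alexandrov \cite{Al} for $k=1$ and of Ros \cite{Ro} for $k\geq 2$,
\begin{center}
\emph{a closed connected embedded hypersurface with constant $H_k$ is a round sphere.}
\end{center}
For $k=1$ this fails for immersions, as Wente's tori show \cite{We}. For $k=2$ the immersed case was a problem of Yau. It was solved in 2026 by Yau, You and Zhang \cite{YYZ}; see also Li \cite{Li}.

Gromov \cite[pp.~67--68]{Gr} asked what remains true when the mean curvature is merely pinched. Ciraolo and Vezzoni \cite{CV} answered for embedded hypersurfaces of bounded area that satisfy a uniform touching ball condition. If the oscillation of $H_1$ is small, such a hypersurface is diffeomorphic to a sphere, and its distance from a round one is linear in the oscillation. In this paper we drop both a priori bounds. We determine how much rigidity survives, and we show how much topology can appear.

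Our first result concerns rigidity. A \emph{filling} of a closed immersed hypersurface $X\colon M\to\RR^{n+1}$ is an extension of $X$ to an immersion of a compact manifold $\Om$ with $\pa\Om=M$. We denote by $w(y)$ the winding number of $X$ around $y$. For an embedding, $w$ is the characteristic function of the enclosed domain.

\begin{theorem}\label{rigid}
Let $2\leq k\leq n$, and let $X\colon M\to\RR^{n+1}$ be a smooth, closed, connected, two-sided immersed hypersurface with $H_k>0$, contained in a ball of radius $R$. Choose the unit normal $\nu$ so that $H_1>0$, and set
\[
\delta=(1+R)\int_M|H_k-1| .
\]
Then there are an integer $N\geq0$, points $c_1,\dots,c_N$ and disjoint closed sets $M_1,\dots,M_N\subset M$ such that
\begin{gather}
\Big|M\setminus\bigcup_j M_j\Big|+\sum_j\big||M_j|-|\Sbb^n|\big|\leq C\delta,\label{area}\\
\sum_j\int_{M_j}\Big(\big||X-c_j|-1\big|+|\nu-(X-c_j)|^2\Big)\leq C\delta,\label{tilt}\\
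\int_{\RR^{n+1}}\Big|w-\sum_j\chi_{B_1(c_j)}\Big|\leq C\delta.\label{volume}
\end{gather}
The constant $C$ depends only on $n$. The same holds for $k=1$ if $X$ has a filling with outer normal $\nu$.
\end{theorem}

No smallness is assumed, and $C$ does not depend on the number of spheres, which may overlap. The linear rate is optimal, and so is the dependence on $R$ when $k<n$ (Remark \ref{optimal}).

For embedded hypersurfaces, closeness to a single sphere is known under hypotheses that exclude bubbling; see \cite{CV,KM,FZ} for $k=1$ and \cite{CRV,Sch} for other curvature functions. The quantitative study of bubbling began with Ciraolo and Maggi \cite{CM} and was continued by Julin and Niinikoski \cite{JN} and Poggesi \cite{Po}. For $k\geq2$ the closest results are the compactness theorem of Santilli \cite{Sa} and the estimates of Gavitone, Masiello, Paoli and Poggesi \cite{GMPP}. These works on bubbling treat embedded hypersurfaces, and the optimal rate is recorded as open in \cite{Po,GP}.

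If $|H_k-1|\leq\ep$, Theorem \ref{rigid} says that $M$ consists of spheres up to a relative error $C(1+R)\ep$. It says nothing once $R$ is of order $1/\ep$. Our second result shows that, when $R$ is free, pinching allows a large class of topological types.

\begin{theorem}\label{flexible}
Let $1\leq k\leq n-1$, and let $\Om\subset\RR^{n+1}$ be a smooth compact domain with a handle decomposition in which all indices are at most
\[
m=\Big\lfloor\frac{n-k}{2}\Big\rfloor+1 .
\]
Then for every $\ep>0$ an ambient isotopy carries $\Om$ to a domain whose boundary satisfies $|H_k-1|<\ep$.
\end{theorem}

For the mean curvature, all handles up to the middle dimension $(n+1)/2$ are allowed. In the other direction, Sha \cite{Sh} and Wu \cite{Wu} showed that $H_k>0$ forces a decomposition with indices at most $n-k$. The two bounds agree when $n-k$ is $1$ or $2$, which gives the following.

\begin{corollary}\label{iff}
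Let $\max\{1,n-2\}\leq k\leq n$, and let $S\subset\RR^{n+1}$ be a smooth closed connected embedded hypersurface. The following are equivalent:
\begin{itemize}
\item[(i)] $S$ is isotopic to a hypersurface with $H_k>0$;
\item[(ii)] for every $\ep>0$, $S$ is isotopic to a hypersurface with $|H_k-1|<\ep$.
\end{itemize}
Moreover, if $n\geq4$, $1\leq k\leq n-2$ and $\ep>0$, then every finitely presented group is the fundamental group of a closed embedded hypersurface of $\RR^{n+1}$ with $|H_k-1|<\ep$.
\end{corollary}

Thus pinching of the mean curvature in $\RR^4$, or of the scalar curvature in $\RR^4$ and $\RR^5$, has exactly the same topological consequences as positivity. Theorem \ref{flexible} is a pinched counterpart of the theorem of Lawson and Michelsohn \cite{LM}, who attach handles while keeping $H_1>0$. Their handles are thin and strongly curved, whereas here the equation prescribes the thickness of each handle. The familiar pinched examples are tubes around large closed submanifolds and spheres joined by small necks, as in \cite{Ka,BM} and in the example of Ros in \cite[Remark 5.2]{CV}.

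Two questions are left open. For $n-k\geq3$ we do not know whether all handles of index between $m+1$ and $n-k$ can be realized. Also, the proof of Theorem \ref{rigid} needs a Minkowski formula, so it does not cover the general curvature functions treated by moving planes in \cite{CRV}.

We now describe the proofs. Theorem \ref{rigid} starts from the filling theorem of \cite{YYZ} and from the argument of Ros \cite{Ro} and Montiel and Ros \cite{MR}, which combines the Minkowski formula with the Heintze--Karcher inequality \cite{HK}. As in \cite{DM,JN}, we work with the distance $d$ from the boundary. The function $f=\frac12(1-d)_+^2$ solves $|\nabla f|^2=2f$ exactly, and it solves $\Delta f=n+1$ up to a measure of mass $C\delta$. Near a point at depth almost $1$, the difference between $f$ and a paraboloid is therefore almost harmonic and almost homogeneous of degree one. Such a function is almost linear, and its linear part only moves the center. This gives the linear rate.

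For Theorem \ref{flexible} we write $\Om$ as a neighborhood of a submanifold with discs attached, dilate by a large factor, and surround each piece by a tube with $H_k$ close to $1$. A chain of Delaunay-type hypersurfaces closes each tube along its boundary. The closed tubes are tangent along the attaching spheres, and there we insert families of small necks.

Section \ref{prelim} fixes the notation and states the results that we quote, and Section \ref{lemmas} contains the lemmas. Theorem \ref{rigid} is proved in Section \ref{proof1}. Theorem \ref{flexible} and Corollary \ref{iff} are proved in Section \ref{proof2}.

\section{Notation and preliminary results}\label{prelim}

All manifolds are smooth, and $C$ denotes a constant depending only on $n$. The principal curvatures $\kappa_i$ are the eigenvalues of $d\nu$. We set $H_j=\sigma_j(\kappa)/\binom nj$, $H_0=1$ and $H=H_1$.

We use the following classical facts; see \cite{MR}. A closed hypersurface has a point where it is strictly convex. If it is connected and $H_k>0$, then, for a suitable choice of $\nu$, the vector $\kappa$ lies everywhere in the G\r{a}rding cone $\{\sigma_1,\dots,\sigma_k>0\}$. In this cone $H_j\geq H_k^{j/k}$ for $j\leq k$, so that
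\begin{equation}\label{maclaurin}
(1-H_j)_+\leq|H_k-1|,\qquad 0\leq j\leq k .
\end{equation}
Deleting an entry of $\kappa$ gives a point of the G\r{a}rding cone of order $k-1$. Hence any $n-k+1$ principal curvatures have positive sum. Finally, the Minkowski formula reads
\begin{equation}\label{minkowski}
\int_MH_{k-1}=\int_MH_k\,X\cdot\nu .
\end{equation}

\begin{thmx}[Yau, You and Zhang \cite{YYZ}]\label{filling}
Let $X\colon M\to\RR^{n+1}$, $n\geq2$, be a closed immersed hypersurface with unit normal $\nu$. If $nH-\kappa_i\geq0$ everywhere for all $i$, then $X$ has a filling with outer normal $\nu$.
\end{thmx}

This applies when $H,H_2>0$, because $\sum_i\kappa_i^2=n^2H^2-n(n-1)H_2$.

\begin{thmx}[Sha \cite{Sh}, Wu \cite{Wu}]\label{shawu}
Let $\Om\subset\RR^{n+1}$ be a compact domain. If any $p$ principal curvatures of $\pa\Om$ have positive sum at every point, then $\Om$ has a handle decomposition with all indices at most $p-1$.
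\end{thmx}

\subsection{The distance from the boundary}\label{distance}

Let $\Om$ be a filling with $H>0$ and $X(M)\subset\overline B_R$. We give $\Om$ the flat metric pulled back by $X$, and denote by $d$ the distance from $M$ in $\Om$. A \emph{segment} in $\Om$ is a curve that $X$ maps onto a straight segment at constant speed. A segment is determined by its initial point and velocity. Therefore:
\begin{equation}\label{star}
\text{$X$ is injective on the set of points joined to a given point by a segment.}
\end{equation}
In particular, for $r\leq d(z)$ we may identify the ball $B_r(z)\subset\Om$ with a Euclidean ball.

For $p\in M$, let $\gamma_p\colon[0,\ell(p)]\to\Om$ be the inner normal segment up to the cut point, so that $d(\gamma_p(t))=t$. We call it the \emph{ray} of $p$. The function $\ell$ is continuous, and $\ell\leq R$ because $X(\Om)\subset\overline B_R$. The cut locus is a null set, and
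\begin{equation}\label{rays}
\int_\Om\phi=\int_M\int_0^{\ell(p)}\phi(\gamma_p(t))\,J\,dt\,dp,\qquad J=\prod_{i=1}^n(1-t\kappa_i).
\end{equation}
For $t<\ell(p)$ all the factors of $J$ are positive, so
\begin{equation}\label{amgm}
0<J\leq(1-tH)^n\leq 1-tH\leq1 .
\end{equation}
For $A\subset M$ we denote by $\Om(A)$ the union of the rays of the points of $A$. We set
\[
f=\tfrac12(1-d)_+^2 .
\]
This function is $1$-Lipschitz and satisfies
\begin{equation}\label{eikonal}
|\nabla f|^2=2f\quad\text{almost everywhere.}
\end{equation}

\subsection{Hypersurfaces of revolution}\label{revolution}

If $\Sigma$ is a hypersurface of $\RR^{q+1}$ with $k\leq q\leq n$, then $H_k$ will mean the curvature of $\Sigma\times\RR^{n-q}$, that is $\sigma_k/\binom nk$. With this convention, the round $q$-sphere with $H_k=1$ has radius
\[
r_q=\Big(\tbinom qk\Big/\tbinom nk\Big)^{1/k}.
\]

Let $q\geq k+1$ and $\Sigma=\{(y,t)\in\RR^q\times\RR:|y|=\varphi(t)\}$, and put $s=(1+\varphi'^2)^{-1/2}$. The principal curvatures are $s/\varphi$, with multiplicity $q-1$, and $-s^3\varphi''$. Thus $H_k=1$ is a regular second order equation for $\varphi>0$. It has the first integral
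\begin{equation}\label{integral}
\varphi^{q-k}s^k-r_q^{-k}\varphi^q=\tau .
\end{equation}
Let $\varphi_a$ be the solution with $\varphi_a(0)=a$ and $\varphi_a'(0)=0$. For $a=r_q$ it describes a sphere, and for $a=r_{q-1}$ a cylinder. For $r_{q-1}<a<r_q$ we have $\tau>0$, and \eqref{integral} shows that $\varphi_a$ is periodic, with maximum $a$ and a positive minimum $b$. These are the analogues of Delaunay's unduloids.

As $a\to r_q$, both $\tau$ and $b$ tend to $0$. If a minimum is placed at $t=0$, the adjacent part of the unduloid is the double graph $t=\pm v(|y|)$, where
\[
v(r)=\int_b^r\frac{s}{\sqrt{1-s^2}},\qquad s(r)^k=\Big(\frac r{r_q}\Big)^k+\tau r^{k-q}.
\]
The integral over $[b,2b]$ is $O(b)$ by scaling. Since $\tau\leq b^{q-k}$, we have $s^k\leq3/4$ on $[2b,r_q/4]$. It follows that
\begin{equation}\label{necklimit}
v(r)\to r_q-\sqrt{r_q^2-r^2}\quad\text{smoothly on compact subsets of }(0,r_q).
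\end{equation}

\section{Technical lemmas}\label{lemmas}

The first two lemmas are used for Theorem \ref{rigid}. They are stated in the setting of Subsection \ref{distance}.

\begin{lemma}\label{defect}
There are a function $E\geq0$ on $M$ and a signed measure $\mu$ on $\Om$ such that $\Delta f=n+1+\mu$ in the interior of $\Om$ and
\begin{equation}\label{mass}
|\mu|(\Om)\leq\cE:=\int_ME\leq|M|-(n+1)|\Om|+2(n+1)R\int_M(1-H)_+ .
\end{equation}
Moreover, for every $p\in M$ and every bounded Lipschitz function $\psi$ on $[0,\infty)$,
\begin{equation}\label{test}
\Big|\psi(0)+\int_0^{\ell(p)}\big[(1-t)_+\psi'-(n+1)\psi\big]J\,dt\Big|\leq E(p)\sup|\psi| .
\end{equation}
\end{lemma}

\begin{proof}
Fix $p$, put $Z=(1-t)_+J$, and consider on $[0,\ell]$ the measure
\[
\mu_p=\big(-Z'-(n+1)J\big)\,dt+Z(\ell)\,\delta_\ell ,
\]
where $\delta_\ell$ is the Dirac mass at $\ell=\ell(p)$. Let $E(p)$ be its total variation, and let $\mu=\int_M(\gamma_p)_\#\mu_p\,dp$. An integration by parts shows that the left side of \eqref{test} is $|\int\psi\,d\mu_p|$, which proves \eqref{test}. If $\phi$ is smooth with compact support in the interior of $\Om$, then \eqref{rays} gives
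\[
-\int_\Om\nabla f\cdot\nabla\phi=\int_M\int_0^\ell Z\,(\phi\circ\gamma_p)'\,dt\,dp=(n+1)\int_\Om\phi+\int_\Om\phi\,d\mu .
\]

It remains to prove \eqref{mass}. For $t<\min\{1,\ell\}$ the function $\kappa\mapsto(\kappa-1)/(1-t\kappa)$ is convex on $\{t\kappa<1\}$. By Jensen's inequality and \eqref{amgm},
\[
-Z'-(n+1)J=J\sum_i\frac{\kappa_i-1}{1-t\kappa_i}\geq nJ\,\frac{H-1}{1-tH}\geq-n(1-H)_+ .
\]
For $1<t<\ell$ the density is $-(n+1)J\geq-(n+1)(1-H)_+$. So the negative part of $\mu_p$ has mass at most $(n+1)R(1-H)_+$. The total mass of $\mu_p$ is $1-(n+1)\int_0^\ell J\,dt$. Integrating over $M$, we obtain \eqref{mass}.
\end{proof}

The next lemma is the source of the linear rate.

\begin{lemma}\label{local}
There is $\eta\in(0,10^{-2})$, depending only on $n$, with the following property. Suppose that $d(z)\geq1-\eta$ and $\beta:=|\mu|(B_{3/4}(z))\leq\eta$. Then there is $a\in B_{1/100}(z)$ such that $h=f-\frac12|x-a|^2$ satisfies
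\begin{equation}\label{localest}
\sup_{B_{1/2}(a)}|h|\leq10^{-4},\qquad\int_{B_{1/4}(a)}\big(|h|+|\nabla h|^2\big)\leq C\beta .
\end{equation}
\end{lemma}

\begin{proof}
Let $B=B_{3/4}(z)$, and let $G$ be the Newtonian potential of the restriction of $\mu$ to $B$. Then $\Delta G=\mu$ in $B$ and $\|G\|_{W^{1,1}(B)}\leq C\beta$. The function $f_0=f-G$ solves $\Delta f_0=n+1$ in $B$.

Consider any sequence of such data with $\eta\to0$. The functions $f$ are $1$-Lipschitz and $0\leq f\leq\frac12(|x-z|+\eta)^2$. Any limit $f_\infty$ solves $\Delta f_\infty=n+1$ and satisfies $0\leq f_\infty\leq\frac12|x-z|^2$. By the strong maximum principle, $f_\infty=\frac12|x-z|^2$. The functions $f_0$ have the same limit in $L^1(B)$, hence smoothly on $B_{2/3}(z)$. Therefore, if $\eta$ is small, $f_0$ has a critical point $a\in B_{1/100}(z)$ for which the first inequality in \eqref{localest} holds. Also $|\nabla G|\leq C$ on $B_{1/2}(a)$, so that
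\begin{equation}\label{G2}
\int_{B_{1/2}(a)}|\nabla G|^2\leq C\beta .
\end{equation}

We take $a$ as the origin and write $h=h_0+G$, where $h_0$ is harmonic and $\nabla h_0(0)=0$. Equation \eqref{eikonal} becomes
\begin{equation}\label{euler}
h-x\cdot\nabla h=\tfrac12|\nabla h|^2 .
\end{equation}
Let $I(r)$ and $I_0(r)$ be the averages of $|\nabla h|^2$ and $|\nabla h_0|^2$ over $B_r$. Since $h_0-x\cdot\nabla h_0$ is harmonic, \eqref{euler} and the mean value property give
\[
|I(r)-2h_0(0)|\leq C\beta\qquad\text{for }r=\tfrac18\text{ and }r=\tfrac12 .
\]
As $\nabla h_0$ is harmonic and vanishes at the origin, $I_0(\frac18)\leq\frac1{16}I_0(\frac12)$. Using \eqref{G2} twice, we find
\[
I(\tfrac12)\leq I(\tfrac18)+C\beta\leq2I_0(\tfrac18)+C\beta\leq\tfrac18I_0(\tfrac12)+C\beta\leq\tfrac14I(\tfrac12)+C\beta .
\]
Hence $I(\frac12)\leq C\beta$.

By \eqref{euler}, the harmonic function $h_0-x\cdot\nabla h_0$ now has norm at most $C\beta$ in $L^1(B_{1/2})$, and so also in $L^2(B_{1/4})$. The operator $1-x\cdot\nabla$ multiplies homogeneous harmonic polynomials of degree $j$ by $1-j$, and $h_0$ has no term of degree one. Thus $\|h_0\|_{L^2(B_{1/4})}\leq C\beta$, which completes the proof.
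\end{proof}

The remaining lemmas are used for Theorem \ref{flexible}. The first one closes a cylinder by a spherical cap. The second one joins such a cap to the side of another cylinder.

\begin{lemma}\label{cap}
Let $k+1\leq q\leq n$ and $\ep>0$. There is a function $\varphi$ on $[0,\infty)$, smooth and positive for $t>0$, such that
\[
\varphi(t)=\sqrt{2r_qt-t^2}\quad\text{for }t\leq r_q,\qquad\varphi(t)=r_{q-1}\quad\text{for large }t,
\]
and the boundary of $\mathcal C_q=\{(y,t)\in\RR^q\times[0,\infty):|y|\leq\varphi(t)\}$ satisfies $|H_k-1|\leq\ep$.
\end{lemma}

\begin{proof}
The map $a\mapsto\varphi_a$ is uniformly continuous from $[r_{q-1},r_q]$ to $C^2([0,r_q/2])$. Take a partition $r_q=a_0>a_1>\dots>a_l=r_{q-1}$. Set $t_0=r_q$ and $\varphi=\varphi_{a_0}(\cdot-t_0)$ on $[0,t_0]$.

Suppose that $\varphi$ is defined up to $t_j$ and equals $\varphi_{a_j}(\cdot-t_j)$ just before $t_j$. On $[t_j,t_j+r_q/2]$ we pass from this function to $\varphi_{a_{j+1}}(\cdot-t_j)$ by a fixed cut-off. If $j+1<l$, we follow the new function up to a maximum point $t_{j+1}>t_j+r_q/2$ and repeat. The last function is the constant $r_{q-1}$. We have $H_k=1$ outside the transition intervals, and $|H_k-1|\leq\ep$ on them if the partition is fine enough.
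\end{proof}

Write $y=(y',y'')\in\RR^k\times\RR^{q-k}$, and consider the ball and the solid cylinder
\[
K^+=\{|y|^2+(t-r_q)^2\leq r_q^2\},\qquad K^-=\{|y'|^2+(t+r_k)^2\leq r_k^2\}.
\]
Their boundaries have $H_k=1$, and they meet only at the origin.

\begin{lemma}\label{neck}
Let $k+1\leq q\leq n$ and $\ep,\sigma>0$. One can modify $K^+\cup K^-$ inside $\{|y|<\sigma,\ |t|<\sigma\}$ to obtain a smooth $O(k)\times O(q-k)$-invariant domain $K$ whose boundary satisfies $|H_k-1|\leq\ep$. The modification moves $\pa K^-$ as a graph and then joins the two pieces by a neck of revolution around the $t$-axis.
\end{lemma}

\begin{proof}
Near the origin, $\pa K^-$ and $\pa K^+$ are the graphs $t=-u_0(y)$ and $t=u_1(y)$. Here
\[
u_i=\tfrac12Q_iy\cdot y+v_i,\qquad Q_i\geq0,\qquad\sigma_k(Q_i)=\tbinom nk,\qquad0\leq v_i=O(|y|^4).
\]
For $\theta\in[0,1]$, the matrix $(1-\theta)Q_0+\theta Q_1$ is nonnegative and has rank at least $k$. Let $Q_\theta$ be its positive multiple with $\sigma_k(Q_\theta)=\binom nk$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For small $\lambda>0$ we replace $u_0$ by
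\[
u=\tfrac12Q_\theta y\cdot y+(1-\theta)v_0+\theta v_1,\qquad\theta=\chi\big(\lambda\log(1/|y|)\big).
\]
Then $u\geq0$, $u=u_0$ for $|y|\geq e^{-1/\lambda}$, and $u=u_1$ for $|y|\leq e^{-2/\lambda}$. In between, $|y||D\theta|+|y|^2|D^2\theta|\leq C\lambda$, so that
\[
|Du|\leq C|y|,\qquad|D^2u-Q_\theta|\leq C(\lambda+|y|^2).
\]
Hence $|H_k-1|\leq\ep$ on the new graph if $\lambda$ is small. We fix such a $\lambda$.

Near the origin we now have two tangent balls of radius $r_q$. Fix a small $r>0$ such that this holds for $|y|\leq2r$. Over $|y|\leq r$ we replace the two graphs by the neck of an unduloid, and we interpolate by a cut-off over $r\leq|y|\leq2r$. By \eqref{necklimit}, if the neck is narrow enough, the two sheets remain disjoint over this annulus and satisfy $|H_k-1|\leq\ep$.
\end{proof}

The last lemma puts $\Om$ in a normal form. The first half of its proof is the usual compression argument for thickenings; compare \cite{Wa}. Corners are smoothed without mention.

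\begin{lemma}\label{spine}
Let $\Om$ and $m$ be as in Theorem \ref{flexible}. There are a compact submanifold with boundary $F\subset\RR^{n+1}$, of dimension $n-k$, and an immersed finite union $D$ of $m$-discs, such that:
\begin{itemize}
\item[(i)] the interior of $D$ is embedded and disjoint from $F$;
\item[(ii)] $P=\pa D$ is immersed in the interior of $F$, and its only multiple points are finitely many transverse double points;
\item[(iii)] the inner unit conormal $e$ of $D$ along $P$ is orthogonal to $F$, and its two values at each double point are opposite;
\item[(iv)] $\Om$ is isotopic to a tubular neighborhood of $F$ with handles attached along $D$.
\end{itemize}
\end{lemma}

\begin{proof}
Order the handles by index, and let $W$ be the union of those of index less than $m$. We claim that $W\cong F\times B^{k+1}$, where $F$ is an $(n-k)$-manifold with handles of the same indices. This is clear for the $0$-handles.

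Suppose that it holds at some stage, and attach a handle of index $j\leq m-1$, so that $2j\leq n-k$. The current $F$ is a regular neighborhood of a complex $\Gamma$ of dimension at most $j$. The attaching sphere $S^{j-1}$ lies in the $n$-manifold $\pa(F\times B^{k+1})$. Since $(j-1)+(j+k)<n$, it generically misses $\Gamma\times\Sbb^k$, and so it can be isotoped into $\pa F\times B^{k+1}$. Since $2(j-1)<n-k-1$, its projection to $\pa F$ is generically an embedding, and so it can be isotoped into $\pa F\times\{0\}$.

The last $k+1$ vectors of the framing of the handle form a section of a bundle over $S^{j-1}$. Its fibre is the Stiefel manifold $V_{k+1}(\RR^{n+1-j})$, which is $(n-k-j-1)$-connected. As $j-1\leq n-k-j-1$, the framing is homotopic to one in which these vectors are the coordinate directions of $B^{k+1}$. The handle is then the product of $B^{k+1}$ with a $j$-handle attached to $F$. This proves the claim.

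By uniqueness of tubular neighborhoods, we may assume that the fibres $\{x\}\times B^{k+1}$ are small round normal discs of $F\subset\RR^{n+1}$. Now $\pa W$ is the double of $F\times B^k$, and each half is a regular neighborhood of a complex of dimension at most $m-1$. Since $2(m-1)<n$, the attaching spheres of the $m$-handles generically miss one of these complexes. They can therefore be isotoped together into the other half, and hence into $\operatorname{int}F\times\Sbb^k$.

Since $2(m-1)\leq n-k$, their projection to $F$ is generically an immersion whose only multiple points are transverse double points. The two points above a double point are distinct points of $\Sbb^k$. A fibre-preserving isotopy, supported near that fibre, makes them antipodal. Finally, we make the cores of the $m$-handles radial near $\pa W$ and extend them radially to $F$. This gives $D$.
\end{proof}

\section{Proof of Theorem \ref{rigid}}\label{proof1}

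We may assume that the ball of radius $R$ is centered at the origin. A filling $\Om$ exists by Theorem \ref{filling} if $k\geq2$, and by hypothesis if $k=1$. We first bound the quantity $\cE$ of Lemma \ref{defect}. Then we locate the centers, and finally we carry the estimates along the rays to $M$.

\subsection{Step 1. The bound on $\cE$}
The divergence theorem on $\Om$ gives $\int_MX\cdot\nu=(n+1)|\Om|$. By \eqref{maclaurin} and \eqref{minkowski},
\[
|M|\leq\int_MH_{k-1}+\int_M|H_k-1|\leq(n+1)|\Om|+\delta .
\]
Together with \eqref{mass} and \eqref{maclaurin}, this yields
\begin{equation}\label{Edelta}
\cE\leq C\delta .
\end{equation}

Let $\eta$ be given by Lemma \ref{local}. Fix a smooth function $\Phi\geq0$, supported in $[1-\eta,1-\eta/2]$, with $\int\Phi(t)(1-t)^n\,dt=1$. The function
\[
\psi(t)=(1-t)^{-n-1}\int_t^1\Phi(s)(1-s)^n\,ds,
\]
extended by zero for $t\geq1$, is smooth and bounded. It satisfies $\psi(0)=1$ and $(1-t)_+\psi'-(n+1)\psi=-\Phi$. Applying \eqref{test} to $\psi$ and to the constant $1$, we get
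\begin{equation}\label{tworays}
\Big|1-\int_0^{\ell(p)}\Phi J\,dt\Big|\leq CE(p),\qquad\Big|1-(n+1)\int_0^{\ell(p)}J\,dt\Big|\leq E(p).
\end{equation}
Consequently, for every Borel set $A\subset M$,
\begin{equation}\label{transfer}
\Big||A|-\int_{\Om(A)}\Phi(d)\Big|+\Big||A|-(n+1)|\Om(A)|\Big|\leq C\int_AE .
\end{equation}

\subsection{Step 2. The centers}
Let $\Lambda=\{d\geq1-\eta\}$, and choose a maximal family of points $z_j\in\Lambda$ with mutual distances in $\Om$ at least $1/10$. The balls $B_{1/10}(z_j)$ cover $\Lambda$.

The balls $B_{3/4}(z_j)$ have overlap at most $C$. Indeed, suppose that $x$ lies in several of them. The corresponding balls $B_{1/20}(z_j)$ are disjoint, and each of their points is joined to $x$ by a segment of length less than $1$. By \eqref{star}, their images are disjoint subsets of a unit ball.

Thus the numbers $\beta_j=|\mu|(B_{3/4}(z_j))$ have sum at most $C\cE$. We number the points so that $\beta_j\leq\eta$ exactly for $j=1,\dots,N$. There are at most $C\cE$ other indices.

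For $j\leq N$, let $a_j$ and $h_j$ be given by Lemma \ref{local}, and set
\[
c_j=X(a_j),\qquad\Lambda_j=\Lambda\cap B_{1/2}(a_j).
\]
On $\Lambda$ we have $f\leq\eta^2/2$, so \eqref{localest} gives $\Lambda_j\subset B_{1/50}(a_j)$. Hence the sets $\Lambda_j$ are disjoint, they are open and closed in $\Lambda$, and $\Lambda_j\supset\Lambda\cap B_{1/10}(z_j)$.

Let $M_j$ be the closed set of points whose ray meets $\Lambda_j$, and let $M_0=M\setminus\bigcup_{j\geq 1} M_j$. The intersection of a ray with $\Lambda$ is connected. Therefore the $M_j$ are disjoint and $\Om(M_j)\cap\Lambda=\Lambda_j$ for $j\geq1$. We put
\[
\cE_j=\beta_j+\int_{M_j}E,\qquad\text{so that}\qquad\sum_{j=1}^N\cE_j\leq C\cE .
\]

Since $\Phi$ vanishes near $1$, the quantity $\Phi(d)=\Phi(1-\sqrt{2f})$ is a Lipschitz function of $f$. Also $\int_{\RR^{n+1}}\Phi(1-|x|)\,dx=|\Sbb^n|$. By \eqref{localest}, the integral of $\Phi(d)$ over $\Lambda_j$ differs from $|\Sbb^n|$ by at most $C\beta_j$. The set $\Om(M_0)\cap\Lambda$ is covered by at most $C\cE$ balls of radius $1/10$. So \eqref{transfer} gives
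\begin{equation}\label{pieces}
\big||M_j|-|\Sbb^n|\big|+\big||\Om(M_j)|-|B_1|\big|\leq C\cE_j,\qquad|M_0|+|\Om(M_0)|\leq C\cE .
\end{equation}
In view of \eqref{Edelta}, this proves \eqref{area}.

\subsection{Step 3. Conclusion}
Fix $1\leq j\leq N$, and let $g$ be the integrand in \eqref{tilt}. On $M_j$ we have $|X-c_j|\leq2$, so $g\leq C$.

Let $p\in M_j$, and let $t<\ell(p)$ lie in the support of $\Phi$. At the point $\gamma_p(t)$ we have $\nabla f=(1-t)\nu(p)$. Using \eqref{euler}, we find there
\[
\nabla h_j=\nu(p)-(X(p)-c_j),\qquad(1-t)\,\nu(p)\cdot\nabla h_j=h_j+\tfrac12|\nabla h_j|^2 .
\]
The first identity gives $|X(p)-c_j|^2-1=|\nabla h_j|^2-2\nu(p)\cdot\nabla h_j$. Since $1-t\geq\eta/2$, it follows that
\[
g(p)\leq C\big(|h_j|+|\nabla h_j|^2\big)(\gamma_p(t)).
\]
We multiply by $\Phi J$ and integrate. By \eqref{tworays}, \eqref{rays} and \eqref{localest},
\begin{equation}\label{gest}
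\int_{M_j}g\leq C\int_{\Lambda_j}\big(|h_j|+|\nabla h_j|^2\big)+C\int_{M_j}E\leq C\cE_j .
\end{equation}
This proves \eqref{tilt}.

For $p\in M_j$, the closed ball of radius $1-\eta$ around $\gamma_p(1-\eta)$ contains $a_j$ and the whole ray of $p$. So every point of $\Om(M_j)$ is joined to $a_j$ by a segment, and $X$ is injective on $\Om(M_j)$ by \eqref{star}.

The function $t\mapsto|X(\gamma_p(t))-c_j|$ is convex. It is at most $1+g(p)$ at $t=0$, and at most $1/50$ for $t\geq1-\eta$. Hence it can exceed $1$ only for $t\leq2g(p)$. Since $J\leq1$, we obtain
\[
\big|X(\Om(M_j))\setminus B_1(c_j)\big|\leq2\int_{M_j}g .
\]
With \eqref{pieces} and \eqref{gest}, this shows that the symmetric difference of $X(\Om(M_j))$ and $B_1(c_j)$ has measure at most $C\cE_j$.

Finally, $w(y)$ is the number of preimages of $y$ in $\Om$ for almost every $y$. Therefore
\[
\int_{\RR^{n+1}}\Big|w-\sum_j\chi_{B_1(c_j)}\Big|\leq|\Om(M_0)|+C\sum_j\cE_j\leq C\delta,
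\]
which is \eqref{volume}. \qed

\section{Proof of Theorem \ref{flexible} and Corollary \ref{iff}}\label{proof2}

\begin{proof}[Proof of Theorem \ref{flexible}]
Let $F$, $D$, $P$ and $e$ be given by Lemma \ref{spine}. The codimension of $F$ is $k+1$. That of $D$ is $q=n+1-m$, and $k+1\leq q\leq n$ because $1\leq m\leq n-k$. Fix a small $\sigma>0$, depending only on $n$. We apply Lemmas \ref{cap} and \ref{neck} with $\ep/2$ in place of $\ep$, and obtain domains $\mathcal C_{k+1}$, $\mathcal C_q$ and $K$. These stay fixed while a dilation factor $L$ tends to infinity.

\smallskip
\emph{Step 1: the tubes.} Let $Y$ be $F$ or $D$, let $q'$ be its codimension, and let $\varphi$ be the profile of $\mathcal C_{q'}$. For $x\in LY$, let $t(x)$ be the intrinsic distance from $x$ to the boundary of $LY$, minus $r_k$. Set
\[
T_L(Y)=\big\{x+y:\ x\in LY,\ t(x)\geq0,\ y\perp T_x(LY),\ |y|\leq\varphi(t(x))\big\}.
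\]
For large $L$, the function $t$ is smooth wherever $\varphi(t)$ is not locally constant. Near $t=0$ the condition on $y$ reads $|y|^2\leq2r_{q'}t-t^2$. So the boundary is smooth.

As $L\to\infty$, the second fundamental forms of $LY$ and of its boundary tend to zero with all their derivatives. Seen from any sequence of its points, each local sheet of $T_L(Y)$ therefore subconverges smoothly, on compact sets, to one of two models. These are the product of $\mathcal C_{q'}$ with a Euclidean space, and the product of the $q'$-ball of radius $r_{q'-1}$ with a Euclidean space. Hence $|H_k-1|<\ep$ on $\pa T_L(Y)$ for large $L$.

We next look for intersections. The tubes have bounded width. By Lemma \ref{spine}(i) and (ii), for large $L$ two different sheets can meet only at bounded distance from $LP$. Consider a limit at such a place, corresponding to $p\in P$. The sets $LF$ and $LD$ converge to the space $T_pF$ and the half-space $T_pP+[0,\infty)\,e(p)$. Up to the factor $T_pP$, and with the origin moved to $r_ke(p)$, the limits of $T_L(F)$ and $T_L(D)$ are $K^-$ and $\mathcal C_q$. They meet only at the origin, and near it $\mathcal C_q$ coincides with $K^+$.

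A second sheet of $T_L(D)$ can appear in the limit only if $p$ is a double point. By Lemma \ref{spine}(iii), the two sheets then lie on opposite sides of a slab of width $2r_k$. So, for large $L$, both $T_L(F)$ and $T_L(D)$ are embedded. They can meet each other only within distance $o(1)$ of the set $\{Lp+r_ke(p):p\in P\}$.

\smallskip
\emph{Step 2: the necks.} Around this set we use the coordinates
\[
(p,y,t)\mapsto Lp+(r_k+t)\,e(p)+y,\qquad p\in P,\quad y\perp T_pD,\quad|y|,|t|\leq3\sigma .
\]
For large $L$ this map is an embedding, again by Lemma \ref{spine}(iii). The normal space of $D$ at $p$ splits orthogonally into a $k$-dimensional part normal to $F$ and a $(q-k)$-dimensional part tangent to $F$. Since $K$ is invariant under $O(k)\times O(q-k)$, it defines a copy of itself in each fibre $\{p=\text{const}\}$, depending smoothly on $p$.

In these coordinates, $\pa T_L(F)$ and $\pa T_L(D)$ are graphs in the $t$-direction. By Step 1, their differences from the graphs of $\pa K^-$ and $\pa K^+$ tend to zero with all derivatives, measured in the Euclidean metric. On $\{|y|\leq\sigma\}$ we replace $T_L(F)\cup T_L(D)$ by the family of copies of $K$. On $\{\sigma\leq|y|\leq2\sigma\}$, where $\pa K^-$ and $\pa K^+$ are a positive distance apart, we interpolate between the corresponding graphs by a fixed cut-off.

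For large $L$ this gives a smooth compact domain $\Om_L$. In the modified region its boundary converges locally smoothly to $\pa K\times\RR^{m-1}$. Hence $|H_k-1|<\ep$ on all of $\pa\Om_L$ for large $L$.

\smallskip
\emph{Step 3: the isotopy type.} The domain $T_L(F)$ is a tubular neighborhood, with rounded corners, of a slightly shrunken copy of $LF$. Linear interpolation of the graph functions undoes the changes of graphs made in Step 2 and in Lemma \ref{neck}. The rest of $\Om_L$ consists of the necks and of $T_L(D)$. Together they form a tube of positive radius around $LD\setminus T_L(F)$, and interpolation of the radius turns this tube into a standard family of handles. By Lemma \ref{spine}(iv) and the isotopy extension theorem, $\Om_L$ is ambient isotopic to $L\Om$, and hence to $\Om$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
Clearly (ii) implies (i). Assume (i). If $k=n$, a hypersurface with $H_n>0$ is strictly convex, and so it is isotopic to the unit sphere. If $n-k$ is $1$ or $2$, any $n-k+1$ principal curvatures have positive sum. By Theorem \ref{shawu}, the enclosed domain has a handle decomposition with indices at most $n-k=m$, and Theorem \ref{flexible} gives (ii).

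Now let $n\geq4$ and $k\leq n-2$, so that $m\geq2$. A finitely presented group is the fundamental group of a finite $2$-complex, which embeds in $\RR^{n+1}$ by general position. A smooth regular neighborhood $\Om$ of it has handles of index at most $2$. Dually, $\Om$ is obtained from $\pa\Om$ by attaching handles of index at least $n-1\geq3$. Hence $\pi_1(\pa\Om)\cong\pi_1(\Om)$, and Theorem \ref{flexible} concludes the proof.
\end{proof}

\begin{remark}\label{optimal}
Theorem \ref{rigid} is optimal in the following senses.

For the ellipsoid with semiaxes $1,\dots,1,1+\ep$ we have $\int|H_k-1|=O(\ep)$. The left side of \eqref{volume} is at least a fixed multiple of $\ep$ for every choice of balls. So the linear rate cannot be improved.

For $k<n$, the tube of radius $r_{n-1}<1$ around a circle of large radius $R$ has $H_k=1+O(1/R)$. Thus $\int|H_k-1|$ stays bounded as $R\to\infty$, while the enclosed volume is of order $R$. Every unit ball has a fixed fraction of its volume outside the tube. Hence the left side of \eqref{volume} is at least a fixed multiple of $R$, and the factor $R$ cannot be reduced.

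For $k=1$ the filling cannot be dispensed with, because of Wente's tori \cite{We}.
\end{remark}

\end{document}
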